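\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Hyperfiniteness and the Topological Type of Spaces of Wavelet Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Needham and Shonkwiler showed that spaces of finite complex frames with prescribed frame operator and norms are connected, and pointed to infinite dimensions as a next step. We determine the corresponding spaces of wavelet frames up to homeomorphism. For every dilation of the line, the wavelet frames with a given translation-invariant frame operator and a given admissible norm form a space homeomorphic to $\ell^2$. In particular, the space of orthonormal wavelets is contractible and locally contractible. The theorem extends to several generators and to integer and scalar dilations of $\R^n$. We also show that these spaces share a metric property with convex sets: in a natural Hilbert norm, an almost nearest point can be chosen continuously.
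\end{abstract}

\maketitle

\section{Introduction}

A frame is a possibly redundant system of vectors from whose inner products a signal can be stably recovered. Its two basic invariants are the frame operator, which one would like to match to the covariance of the noise, and the norms of the vectors, which record the power of the measurements. This paper concerns the shape of the set of frames on which these invariants take given values.

In finite dimensions, Larson's frame homotopy conjecture asserted that the unit norm tight frames form a connected space. It was proved by Cahill, Mixon and Strawn~\cite{CMS}. Needham and Shonkwiler~\cite{NS} recognized the two invariants as a momentum map, proved connectedness for all of their values over $\C$, and proposed the study of infinite-dimensional analogues. Attention has since moved to higher homotopy groups, which govern continuous families of frames~\cite{BKNS}. For equal norm Parseval frames these groups vanish in a range that grows with the number of vectors~\cite{CNS}.

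We treat the infinite-dimensional problem for wavelets. Let $A$ be a \emph{dilation}, that is, a real $n\times n$ matrix whose eigenvalues all have modulus greater than $1$. Put $B=A^{\mathsf T}$ and $d=|\det A|$. A tuple $\psi=(\psi_1,\dots,\psi_L)\in L^2(\R^n)^L$ generates the system
\[
\psi_{\ell,j,m}=d^{j/2}\psi_\ell(A^j\cdot{}-m),\qquad 1\le \ell\le L,\quad j\in\Z,\quad m\in\Z^n .
\]
It is a \emph{wavelet frame} if its \emph{frame operator} $u\mapsto\sum\langle u,\psi_{\ell,j,m}\rangle\psi_{\ell,j,m}$ is bounded and invertible, and a \emph{Parseval wavelet} if this operator is the identity. A frame operator which commutes with translations, as the covariance of stationary noise does, is the Fourier multiplier by a function $s$ satisfying
\[
s(Bx)=s(x),\qquad 0<\operatorname{ess\,inf}s\le\operatorname{ess\,sup}s<\infty .
\]
We call any such multiplier $S$ \emph{stationary}. Let $\W_S\subset L^2(\R^n)^L$ be the space of wavelet frames with frame operator $S$, with the norm topology. Let $\W_S(\vec r)$ be the subspace on which $\|\psi_\ell\|^2=r_\ell$ for each $\ell$.

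Testing $S$ on $\psi_\ell$ shows that $r_\ell\le\|S\|$, and that equality forces $\psi_\ell$ to be orthogonal to the rest of the system. Equality for all $\ell$ therefore forces $S$ to be scalar, and $\W_{\mathrm{Id}}(\vec 1)$ is the space of \emph{orthonormal wavelets}.

The study of these spaces goes back to Dai and Larson~\cite{DL} and to Weiss and his collaborators, who asked whether the orthonormal wavelets are path-connected. The question and its Parseval variant are listed as open in \cite[Section 6]{Larson} and \cite[Problem 2.1]{BR}. Path-connectedness has been established for wavelets coming from a multiresolution analysis~\cite{Wutam}, for those coming from wavelet sets~\cite{Speegle}, for certain classes of Parseval wavelets~\cite{GHSSWW}, and for wavelet frames with no condition on the frame operator~\cite{Bownik}. Our aim is to find the entire topological type.

We need one arithmetic hypothesis. Call $A$ \emph{tidy} if there is an integer $k\ge1$ such that, for each nonzero $\alpha\in\Z^n$, the set $\{j\in\Z: B^j\alpha\in\Z^n\}$ has the form $kI$ for a finite or infinite interval $I\subset\Z$. The following dilations are tidy.
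\begin{itemize}
\item Every integer dilation, with $k=1$.
\item Every real scalar dilation $a\,\mathrm{Id}$, and so \emph{every} dilation of $\R$. If some power of $a$ is rational, let $a^k=p/q$ be the first one, in lowest terms. The set then consists of those $ki$ for which $q^i$ (if $i\ge0$) or $p^{-i}$ (if $i\le 0$) divides $\alpha$. If no power is rational, the set is $\{0\}$.
\item Almost every real dilation, since the set is $\{0\}$ off countably many proper algebraic sets of matrices.
\end{itemize}

\begin{maintheorem}
Let $A$ be a tidy dilation, let $L\ge1$, and let $S$ be stationary. Each of the following spaces is homeomorphic to the Hilbert space $\ell^2$:
\begin{enumerate}
\item[(a)] the space $\W_S$;
\item[(b)] the space $\W_S(\vec r)$, whenever $0<r_\ell<\|S\|$ for all $\ell$;
\item[(c)] the space $\W_{\mathrm{Id}}(\vec1)$ of orthonormal wavelets.
\end{enumerate}
In particular, for $L=1$, every nonempty $\W_S(r)$ is homeomorphic to $\ell^2$.
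\end{maintheorem}

Thus these spaces are nonempty, contractible and locally contractible, and their topology does not depend on any of the data. A continuous family of such frames parametrized by a closed subset of a metric space always extends to the whole space. The connectivity questions above are the case $\{0,1\}\subset[0,1]$ of this statement.

The proof also gives metric information. Each space $\W$ in the theorem is a closed subset of a Hilbert space $(\HH,\|\cdot\|_*)$, defined in Section~\ref{sec:basic}, which induces the $L^2$ topology on $\W$. For every $\gamma>0$ we construct a continuous retraction $R:\HH\to\W$ with
\begin{equation}\label{eq:nearest}
\|R(f)-f\|_*\le(1+\gamma)\dist_*(f,\W)\qquad\text{for all }f\in\HH .
\end{equation}

The role played in \cite{NS} by Atiyah's theorem is played here by the amenability of the group generated by dilations and translations. We approximate a frame by functions whose defining equations split into a continuum of independent finite systems. Such functions can be cut and pasted, and this substitutes for convexity. Two things make the substitution work: a finite rank property, which lets us split the equations without violating them, and an estimate of Paulsen type, which leads back to exact frames.

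Section~\ref{sec:basic} collects background. Section~\ref{sec:parseval} develops the method and proves (a), Section~\ref{sec:general} proves (b) and (c), and Section~\ref{sec:discussion} describes the cases that remain.

\section{Basic Concepts from Wavelet Theory, Ergodic Theory and Topology}\label{sec:basic}

We identify $\psi$ with its Fourier transform $f:\R^n\to\C^L$, where $f(x)=\int\psi(t)e^{-2\pi i\langle x,t\rangle}dt$. The \emph{support} of $f$ is the set $\{f\ne0\}$, and its \emph{Calder\'on sum} is $c_f(x)=\sum_{j\in\Z}|f(B^jx)|^2$.

\begin{thm}[\cite{CCMW,HLW}]\label{thm:char}
For any dilation, a function $f\in L^2(\R^n;\C^L)$ is a Parseval wavelet if and only if, almost everywhere, $c_f=1$ and
\begin{equation}\label{eq:orth}
\sum_{j\,:\,B^j\alpha\in\Z^n}\big\langle f(B^jx),f(B^j(x+\alpha))\big\rangle=0\qquad\text{for all }\alpha\ne0 .
\end{equation}
\end{thm}

The sum is empty for all but countably many $\alpha$, and by dilation it suffices to consider $\alpha\in\Z^n$. Multiplying $f$ by a bounded $B$-invariant function preserves \eqref{eq:orth}. Since $S^{-1/2}$ commutes with dilations and translations, $f\in\W_S$ if and only if $s^{-1/2}f$ is Parseval, that is, if and only if \eqref{eq:orth} holds and $c_f=s$.

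Choose a norm on $\R^n$ in which $B^{-1}$ is a strict contraction. Let $U$ be its unit ball and put $\Omega=U\setminus B^{-1}U$. The sets $B^j\Omega$ partition $\R^n\setminus\{0\}$. Let $\mu$ be the $B$-invariant measure which agrees with Lebesgue measure on $\Omega$, and let $\HH$ be the separable Hilbert space with norm
\[
\|f\|_*^2=\|f\|^2+\|f\|_\mu^2,\qquad \|f\|_\mu^2=\int|f|^2\,d\mu=\int_\Omega c_f .
\]
The use of this norm for wavelets is due to Garrig\'os and Speegle~\cite{GS}. We work in the set
\[
\N=\{f\in\HH: f\text{ satisfies \eqref{eq:orth} and }c_f\le s\}.
\]
It is closed in $\HH$, because along a subsequence of any convergent sequence the vectors $(f(B^jx))_j$ converge in $\ell^2$ for almost every $x$. Moreover,
\begin{equation}\label{eq:topologies}
g_i\in\N,\quad f\in\W_S,\quad \|g_i-f\|\to0\quad\Longrightarrow\quad\|g_i-f\|_*\to0 .
\end{equation}
Indeed, $\|g_i\|_\mu\le\|f\|_\mu$ and $g_i\to f$ weakly in $L^2(\mu)$. So the two norms give the same topology on $\W_S$.

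Let $\Gamma$ be the countable solvable group generated by $B$ and the integer translations. We discard $\Gamma$-invariant null sets without comment, including the countable set of points with nontrivial stabilizer. A \emph{fiber} is a coset $v\in\T^n=\R^n/\Z^n$, and an \emph{orbit} is a set $\{B^jx:j\in\Z\}$. A fiber and an orbit then meet in at most one point.

\begin{thm}[Connes--Feldman--Weiss \cite{CFW}]\label{thm:CFW}
The orbit equivalence relation of a nonsingular action of a countable amenable group on a standard measure space is hyperfinite: off a null set, it is an increasing union of Borel equivalence relations with finite classes.
\end{thm}

A family of subsets of a space is \emph{discrete} if each point has a neighborhood meeting at most one of them. Any retract of a Hilbert space is an absolute retract.

\begin{thm}[Toru\'nczyk \cite{Tor}]\label{thm:Tor}
A complete separable absolute retract $X$ is homeomorphic to $\ell^2$ if the following holds. For every open cover of $X$ and all continuous maps $\phi_m:[0,1]^m\to X$, $m\ge1$, there are continuous maps $\phi_m':[0,1]^m\to X$ whose images form a discrete family and such that $\phi_m(z)$ and $\phi_m'(z)$ always lie in a common member of the cover.
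\end{thm}

Finally we recall the \emph{shorted operator}, or Schur complement~\cite{Anderson}. Let $K$ be the Gram matrix of finitely many vectors $a_x$, and let $Z$ be a set. We write $K/Z$ for the Gram matrix of the projections of the $a_x$ onto the orthogonal complement of those $a_z$ whose index lies in $Z$. It depends only on $K$ and $Z$, satisfies $0\le K/Z\le K$, and is computed block by block when $K$ is block diagonal. It vanishes for some $Z$ with $\rank K$ elements.

\begin{lem}\label{lem:short}
If $K'-K$ is positive semidefinite of rank at most $L$, then so is $K'/Z-K/Z$.
\end{lem}

\begin{proof}
Let $a_x\in H$, and write $K'$ as the Gram matrix of vectors $(b_x,a_x)\in\C^L\oplus H$. Put $M'=\{(b_z,a_z):z\in Z\}^\perp$ and $M=M'\cap(0\oplus H)$. Projecting these vectors onto $M'$ and $M$ gives $K'/Z$ and $K/Z$, respectively. The difference is the Gram matrix of their projections onto $M'\ominus M$, which has dimension at most $L$.
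\end{proof}

\section{Parseval Wavelets and Prescribed Frame Operators}\label{sec:parseval}

From now on $A$ is tidy, with $k$ as in the definition. Put $T=B^k$ and $D=d^k$. Then $\{j:T^j\alpha\in\Z^n\}$ is an interval for each $\alpha\in\R^n$, and \eqref{eq:orth} is equivalent to the same system with $T$ in place of $B$. We call the sets $\{T^jx:j\in\Z\}$ \emph{rays} and write $b_f(x)=\sum_{j\in\Z}|f(T^jx)|^2$. Each orbit consists of $k$ rays, and $c_f$ is the sum of the $k$ corresponding values of $b_f$.

All fiberwise choices below can be made by the Gram--Schmidt process in a fixed enumeration of $\Z^n$, so they are measurable.

\subsection{Kernels of finite rank}

Let $\Lambda=\Z^n\cap T^{-1}\Z^n$. By a \emph{kernel} we mean a measurable function $\kappa(x,y)$ which vanishes unless $x-y\in\Lambda$, whose restriction $\kappa_v$ to each fiber is a positive semidefinite matrix, and for which
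\[
\tau(\kappa):=\int_{\R^n}\kappa(x,x)\,dx=\int_{\T^n}\operatorname{tr}\kappa_v\,dv<\infty .
\]
Set $\kappa^+(x,y)=\kappa(T^{-1}x,T^{-1}y)$, so that $\tau(\kappa^+)=D\tau(\kappa)$. The matrix $\kappa_v$ is block diagonal over cosets of $\Lambda$. The matrices $\kappa^+_v$ consist of the same blocks, moved by $T$ to cosets of $T\Lambda\subset\Z^n$. Hence $\kappa\mapsto\kappa^+$ commutes with taking fiberwise spectral projections.

Write $[f]_v$ for the matrix with $L$ columns whose rows are the $f(x)$, $x\in v$. For $f\in\N$ define
\[
K_f(x,y)=\sum_{j\ge1\,:\,T^j(x-y)\in\Z^n}\langle f(T^jx),f(T^jy)\rangle .
\]
For integer dilations this is a part of the dual Gramian of Ron and Shen~\cite{RS}.

\begin{lem}\label{lem:kernel}
\begin{enumerate}
\item[(i)] If $f\in\N$, then $K=K_f$ is a kernel, $\tau(K)=\|f\|^2/(D-1)$, and
\[
K_v+[f]_v[f]_v^*=K_v^+\le\diag(b_f(x))_{x\in v}.
\]
\item[(ii)] In this case $\int_{\T^n}\rank K_v\,dv\le L/(D-1)$.
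\item[(iii)] Conversely, let $\kappa$ be a bounded kernel with $\kappa_v^+-\kappa_v=[g]_v[g]_v^*$ for some $g:\R^n\to\C^L$. Then $g$ satisfies \eqref{eq:orth}, $K_g=\kappa$, and $b_g(x)=\lim_{j\to\infty}\kappa(T^{-j}x,T^{-j}x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $x\ne y$ and $K(x,y)\ne0$. The interval $\{j:T^j(x-y)\in\Z^n\}$ contains some $j\ge1$. By \eqref{eq:orth} it also contains some $j\le0$. It therefore contains $0$ and $1$, so $x-y\in\Lambda$. For each $j\in\Z$, the $j$th term of the series defines a positive semidefinite matrix on $v$. The terms with $j\ge0$ sum to $K_v^+$, and by \eqref{eq:orth} all the terms sum to $\diag(b_f)$. Finally, $\tau(K)=\sum_{j\ge1}D^{-j}\|f\|^2$.

(ii) For $t>0$ let $P_t$ be the spectral projection of $K$ for $(t,\infty)$. Then $\tau(P_t)\le\tau(K)/t<\infty$. A perturbation of rank $L$ adds at most $L$ eigenvalues above $t$, so
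\[
D\tau(P_t)=\tau(P_t^+)\le\tau(P_t)+L .
\]
Now let $t\to0$.

(iii) The difference $\kappa(T^{-1}x,T^{-1}y)-\kappa(x,y)$ equals $\langle g(x),g(y)\rangle$ if $x-y\in\Z^n$, and is zero otherwise. So all the series in question telescope along the pairs $(T^jx,T^jy)$. As $j\to+\infty$ we have $\kappa(T^jx,T^jy)\to0$, by positivity and the integrability of $\sum_{j\ge0}\kappa(T^jx,T^jx)$. As $j\to-\infty$ with $x\neq y$, this quantity is eventually zero, since $T^j(x-y)\notin\Z^n$.
\end{proof}

\subsection{Approximation by finite clusters}

Join two points of a set $G\subset\R^n$ if they lie in the same fiber or in the same orbit. We call the connected components the \emph{clusters} of $G$. The clusters of a function are those of its support.

For functions supported in $G$, each Calder\'on sum and each equation in \eqref{eq:orth} involves only one cluster of $G$. Consequently, if $g,h\in\N$ are supported in $G$ and $E\cap G$ is a measurable union of clusters of $G$, then
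\begin{equation}\label{eq:paste}
(1-\one_E)g+\one_Eh\in\N .
\end{equation}
We call this \emph{pasting}. With $h=0$ it deletes clusters.

Let $\sim_i$ be the finite equivalence relations which Theorem~\ref{thm:CFW} provides for $\Gamma$. Let $G_i$ be the set of $x$ which are $\sim_i$-equivalent both to the point of $[0,1)^n$ in their fiber and to the point of $\Omega$ in their orbit. The $G_i$ increase to almost all of $\R^n$. Each cluster of $G_i$ lies in one class of $\sim_i$, so it is finite. Put
\[
\N_i=\{g\in\N: g\text{ is supported in }G_i\}.
\]
If $g\in\N$ has finite clusters, then deleting those not contained in $G_i$ gives elements of $\N_i$ which converge to $g$ in $\HH$.

Truncating a general $f\in\N$ destroys \eqref{eq:orth}. The next proposition shows that, thanks to the rank bound, the equations can be restored by a change on few fibers.

\begin{prop}\label{prop:approx}
Every $f\in\N$ is a limit in $\HH$ of functions $g\in\bigcup_i\N_i$ with $b_g\le b_f$.
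\end{prop}

\begin{proof}
\emph{Step 1: cutting the rays.} Let $C\subset\T^n$ be a small open ball about $(\frac12,\dots,\frac12)$, which we also view as a periodic subset of $\R^n$. Almost every ray meets $C$. Indeed, for $m\in\Z^n\setminus\{0\}$ the frequencies $(T^{\mathsf T})^jm$ grow geometrically in a suitable norm, so $\frac1J\sum_{j<J}e^{2\pi i\langle m,T^jx\rangle}\to0$ in $L^2$ of a Gaussian measure. Hence $\frac1J\sum_{j<J}\chi(T^jx)\to\int_{\T^n}\chi$ in that space for every continuous periodic $\chi$, and we may take $\chi$ to be a bump function in $C$.

Since $T^{-j}x\to0$, almost every ray has a first point in $C$, which we call its \emph{top}. For $\varrho>0$ let
\[
G=\{T^{-j}x: j\ge0,\ x\text{ is a top},\ |x|\le \varrho\}.
\]
This set is bounded. For almost every $x$, the sequence $(T^{-j}x)_{j\ge0}$ avoids $C$ once $C$ is small enough. So $\one_G\to1$ locally in measure if $C$ shrinks and $\varrho$ grows sufficiently fast.

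\emph{Step 2: restoring the equations.} Let $K=K_f$. For $v\in C$, all points of $G\cap v$ are tops. Choose $Z_v\subset G\cap v$ with at most $\rank K_v$ elements such that $(K_v|_{G\cap v})/Z_v=0$. Let $Z=\bigcup_{j\ge0}\bigcup_{v\in C}T^{-j}Z_v$. Then
\[
|Z|\le\frac{D}{D-1}\int_C\rank K_v\,dv ,
\]
which tends to $0$ as $C$ shrinks, by Lemma~\ref{lem:kernel}(ii). For every fiber define $\kappa_v=(K_v|_{G\cap v})/Z$, extended by zero. Since shorting respects blocks, $\kappa$ is a kernel. It vanishes on fibers in $C$. We claim that
\begin{equation}\label{eq:plus}
\kappa_v^+=(K_v^+|_{G\cap v})/Z .
\end{equation}
Both sides are block diagonal over the cosets $w\subset v$ of $T\Lambda$, and $T^{-1}w$ lies in a single fiber $u$. If $u\in C$, then $\kappa_u=0$ and $G\cap w=\emptyset$, so both blocks vanish. If $u\notin C$, then $u$ contains no top. In that case $T$ maps $G\cap T^{-1}w$ onto $G\cap w$ and $Z\cap T^{-1}w$ onto $Z\cap w$, so the blocks agree. This proves \eqref{eq:plus}.

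By Lemma~\ref{lem:short}, we can write $\kappa_v^+-\kappa_v=[g]_v[g]_v^*$ with $g$ supported in $G$. On fibers which miss $Z$ we may and do take $g=\one_Gf$. Since $\kappa(x,x)\le K(x,x)$, Lemma~\ref{lem:kernel} gives $b_g\le b_f$, $g\in\N$ and $\|g\|\le\|f\|$. Hence $\|g\|_*\le\|f\|_*$. Now $g=f$ outside $E=(\R^n\setminus G)\cup(Z+\Z^n)$, so $\|\one_Eg\|_*\le\|\one_Ef\|_*$ and
\[
\|g-f\|_*\le2\|\one_Ef\|_*\to0 .
\]

\emph{Step 3: making the clusters finite.} We may now assume that $f$ has bounded support. For large $j$, set $f$ to zero on every orbit which has a support point in $B^{-j}U+(\Z^n\setminus\{0\})$. An orbit has only finitely many such points, so these sets of orbits decrease to a null set as $j\to\infty$. Each remaining support point in $B^{-j}U$ is the only support point in its fiber. It contributes nothing to \eqref{eq:orth}, so we may set $f$ to zero there as well.

Every orbit now has finitely many support points. Set $f$ to zero on each orbit which has a support point outside $G_i$. The result lies in $\N_i$. By dominated convergence, the total change is small when first $j$ and then $i$ is large.
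\end{proof}

\subsection{Pasting as a substitute for convexity}

Fix $i$. For $x\in G_i$, let $\lambda(x)$ be the least first coordinate of a point in the cluster of $x$. Extend $\lambda$ periodically to $G_i+\Z^n$, and elsewhere let it be the fractional part $\{x_1\}$. For $\theta\in[0,1]$ and $p\ge1$ put
\[
E_{\theta,p}=\{x:\{p\lambda(x)\}<\theta\}.
\]
This set is periodic and meets $G_i$ in a union of clusters.

On each of countably many pieces, $\lambda$ is the first coordinate of an element of $\Gamma$. Hence it pushes integrable densities on $\R^n$ forward to integrable densities on $\R$. It follows that $\int_{E_{\theta,p}}\varphi$ is continuous in $\theta$ for $\varphi\in L^1(\R^n)$, and that
\begin{equation}\label{eq:mix}
\int_{E_{\theta,p}}\varphi\longrightarrow\theta\int\varphi\qquad(p\to\infty),
\end{equation}
uniformly in $\theta$ and in $\varphi$ ranging over a compact subset of $L^1(\R^n)$. To see this, approximate the pushed-forward density by step functions.

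Let $\Delta\ge0$ be a function on $\N$ which is given by a convex function on $\R^{L+1}$ of the numbers $\|f_1\|^2,\dots,\|f_L\|^2,\|f\|_\mu^2$. Suppose that its zero set $\W$ is contained in $\W_S$. Let $\D_i\subset\N_i$ be increasing sets containing $0$, with $\D_i$ closed under pasting along clusters of $G_i$, and put $\D=\bigcup_i\D_i$.

\begin{prop}\label{prop:criterion}
Suppose that
\begin{enumerate}
\item[(A)] $\W$ is contained in the closure of $\D$ in $\HH$;
\item[(P)] $\W\neq\emptyset$, and there is a constant $M$ with $\dist_*(g,\W)^2\le M\Delta(g)$ for all $g\in\D$.
\end{enumerate}
Then for every $\gamma>0$ there is a retraction $R:\HH\to\W$ satisfying \eqref{eq:nearest}, and $\W$ is homeomorphic to $\ell^2$.
\end{prop}

Pasting in place of convexity comes from the theory of decomposable sets~\cite{BC}, and the iteration in Step~3 is that of Michael~\cite{Michael}. For the relation between \eqref{eq:nearest} and the topology of intersections with balls, see Tsar'kov~\cite{Tsarkov}. Step~4 follows the pattern of~\cite{DT}.

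\begin{proof}
\emph{Step 1: filling spheres.} Let $O$ be a finite intersection of sets of the form $\{g\in\N:\|g-a\|_*<\varrho,\ \Delta(g)<\delta\}$, with $a\in\HH$. We claim that each map $z\mapsto g_z$ from a sphere to $O\cap\D_i$ is null-homotopic there. Fix $h$ in its image and consider
\[
g_{z,\theta}=(1-\one_{E_{\theta,p}})g_z+\one_{E_{\theta,p}}h .
\]
This is a homotopy in $\D_i$ from the given map to a constant. By \eqref{eq:mix}, the value at $g_{z,\theta}$ of each of the functionals $\|g-a\|_*^2$, $\|g_\ell\|^2$, $\|g\|_\mu^2$ converges, uniformly in $(z,\theta)$, to the convex combination of its values at $g_z$ and $h$. By compactness and the convexity assumption on $\Delta$, the homotopy stays in $O$ for large $p$.

\emph{Step 2: improving a map.} Let $Y$ be a separable metric space. Let $\phi:Y\to\HH$ and $\varepsilon,\varepsilon':Y\to(0,\infty)$ be continuous, with $e(y):=\dist_*(\phi(y),\W)<\varepsilon(y)$. We construct a continuous $\phi':Y\to\HH$ such that
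\begin{equation}\label{eq:improve}
\|\phi'(y)-\phi(y)\|_*<\varepsilon(y),\qquad\dist_*(\phi'(y),\W)<\varepsilon'(y).
\end{equation}

Put $\omega=(\varepsilon-e)/10$. Call two members of a cover \emph{neighbors} if they meet. Every open cover of $Y$ has an open star refinement, and that in turn has a countable open refinement in which each member has finitely many neighbors. So there is a cover $\mathcal V$ of the latter kind such that
\[
\|\phi(y)-\phi(y')\|_*<\omega(y),\qquad\omega(y')<2\omega(y),\qquad\varepsilon'(y')<2\varepsilon'(y)
\]
whenever $y$ and $y'$ lie in neighboring members. For $V\in\mathcal V$ choose $y_V\in V$ and $f_V\in\W$ with $\|f_V-\phi(y_V)\|_*<e(y_V)+\omega(y_V)$. Set
\[
O_V=\big\{g\in\N:\ \|g-\phi(y_V)\|_*<e(y_V)+4\omega(y_V),\ \ M\Delta(g)<\varepsilon'(y_V)^2/4\big\}.
\]
By the triangle inequality, $f_V\in O_{V'}$ for every neighbor $V'$ of $V$, including $V$ itself. By (A), some $g_V\in\D$ lies in the same finitely many relatively open sets.

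The nerve of $\mathcal V$ is a locally finite simplicial complex. For a simplex $\sigma$, let $i(\sigma)$ be the least $i$ such that $g_V\in\D_i$ for all $V\in\sigma$, and put
\[
X_\sigma=\D_{i(\sigma)}\cap\bigcap\{O_{V}:\sigma\cup\{V\}\text{ is a simplex}\}.
\]
Then $g_V\in X_{\{V\}}$, and $X_{\sigma'}\subset X_\sigma$ when $\sigma'\subset\sigma$. By Step~1 and induction over skeleta, $V\mapsto g_V$ extends to a continuous map on the nerve which sends each $\sigma$ into $X_\sigma$. Compose it with the map from $Y$ to the nerve given by a partition of unity, and call the result $\phi'$. For each $y$ we have $\phi'(y)\in\D\cap O_V$ for some $V\ni y$. The second inequality in \eqref{eq:improve} follows from (P), and the first from
\[
e(y_V)+4\omega(y_V)+\omega(y)<e(y)+10\omega(y)=\varepsilon(y).
\]

\emph{Step 3: the retraction.} The set $\W$ is closed in $\HH$. Take $Y=\HH\setminus\W$ and $\phi_0(y)=y$. With $e_0=\dist_*(\cdot,\W)$, put $\varepsilon_0=(1+\gamma/2)e_0$ and $\varepsilon_m=2^{-m-1}\gamma e_0$ for $m\ge1$. Step~2 gives continuous maps $\phi_m$ with
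\[
\|\phi_{m+1}-\phi_m\|_*<\varepsilon_m,\qquad\dist_*(\phi_m,\W)<\varepsilon_m .
\]
They converge locally uniformly to a map $R:Y\to\W$ satisfying \eqref{eq:nearest}. That inequality shows that extending $R$ by the identity on $\W$ gives a continuous map. Thus $\W$ is a complete separable absolute retract.

\emph{Step 4: discrete approximation.} Take a cover of $\W$ and maps $\phi_m$ as in Theorem~\ref{thm:Tor}. Choose a continuous $\beta:\W\to(0,1]$ such that the closed ball in $\W$ of radius $\beta(f)\|f\|_*$ about $f$ always lies in a member of the cover. Let $u_p$ be $B$-invariant functions with values $\pm1$ which tend weak-$*$ to $0$; for instance, extend Rademacher functions from $\Omega$. Define
\[
\Theta_p(f)=e^{i\beta(f)u_p}f=\cos\beta(f)\,f+i\sin\beta(f)\,u_pf .
\]
Then $\Theta_p$ maps $\W$ continuously to itself, and $\|\Theta_p(f)-f\|_*\le\beta(f)\|f\|_*$. Also,
\[
|\langle\Theta_p(f)-g,u_pf\rangle_*|\to\sin\beta(f)\,\|f\|_*^2
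\]
uniformly for $f,g$ in compact sets. We can therefore choose $\phi_m'=\Theta_{p_m}\circ\phi_m$ successively so that, for each $f$ in the image of $\phi_m$, the point $\Theta_{p_m}(f)$ is at distance at least $\frac12\beta(f)\|f\|_*$ from the images of $\phi'_1,\dots,\phi'_{m-1}$.

The new images are compact and pairwise disjoint. If they were not discrete, there would be indices $m_1<m_2<\cdots$ and points $f^j$ in the image of $\phi_{m_j}$ such that $\Theta_{p_{m_j}}(f^j)$ converges to some $g\in\W$. Comparing consecutive terms gives $\beta(f^j)\|f^j\|_*\to0$. Then $f^j\to g$, and so $\beta(g)\|g\|_*=0$, which is impossible. Theorem~\ref{thm:Tor} now applies.
\end{proof}

\subsection{The space $\W_S$}

\begin{thm}\label{thm:parseval}
The space $\W_S$, and in particular the space of Parseval wavelets, is homeomorphic to $\ell^2$ and admits retractions satisfying \eqref{eq:nearest}.
\end{thm}

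\begin{proof}
Take $\Delta(g)=\int_\Omega(s-c_g)$ and $\D_i=\N_i$. Condition (A) is Proposition~\ref{prop:approx}.

For (P), let $g\in\D$, and obtain $g^j$ by deleting the clusters of $g$ which meet $B^{-j}\Omega+\Z^n$. Since the clusters are finite, $g^j\to g$ in $\HH$. Let $\mathbf e_1,\dots,\mathbf e_L$ be the standard basis of $\C^L$, and put
\[
h^j=\sqrt{s-c_{g^j}}\;\one_{B^{-j}\Omega}\,\mathbf e_1 .
\]
For large $j$, each support point of $h^j$ is the only support point of $g^j+h^j$ in its fiber. Hence $g^j+h^j\in\W_S$. Since $\|h^j\|_*^2=(1+d^{-j})\Delta(g^j)\to\Delta(g)$, condition (P) holds with $M=1$.
\end{proof}

\section{The General Case}\label{sec:general}

We now prescribe the norms, so we are in case (b) or (c) of the Main Theorem. The space $\W=\W_S(\vec r)$ is the zero set in $\N$ of
\[
\Delta(g)=\int_\Omega(s-c_g)+\sum_{\ell=1}^L\big|\|g_\ell\|^2-r_\ell\big| .
\]
In case (b) we again take $\D_i=\N_i$. In case (c), where $s=1$ and $r_\ell=1$, the norms are extremal and we need a smaller class. Call $g\in\N$ \emph{sharp} if $c_g$ and the fiber sums $\sum_{x\in v}|g_\ell(x)|^2$, $1\le\ell\le L$, take only the values $0$ and $1$. In case (c), $\D_i$ consists of the sharp elements of $\N_i$. Sharpness is preserved by pasting, and in particular by deleting clusters.

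It remains to verify (A) in case (c), and (P) in both cases.

\subsection{Approximating orthonormal wavelets}

\begin{lem}\label{lem:sharp}
Condition \textup{(A)} holds in case \textup{(c)}.
\end{lem}

\begin{proof}
For $g\in\N$, let $P_g$ be the fiberwise projection onto the range of $K_g$. By Lemma~\ref{lem:kernel}, it is a kernel, $K_g\le P_g$, and
\begin{equation}\label{eq:gap}
\tau(P_g-K_g)\le\frac{L-\|g\|^2}{D-1}.
\end{equation}
We note that if $K_g=P_g$, then $b_g$ takes only the values $0$ and $1$. Indeed, $(K_g^+)_v$ is then a projection lying below $\diag(b_g)\le\mathrm{Id}$, so its range is supported where $b_g=1$. Thus $g$ vanishes on each ray where $b_g<1$.

Let $f$ be an orthonormal wavelet. Then $K_f=P_f$ by \eqref{eq:gap}, so $f$ is supported on exactly one ray of each orbit. Let $g\to f$ as in Proposition~\ref{prop:approx}. Since $b_g\le b_f$, each $g$ is supported on these same rays.

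The matrices $\Pi_v=(P_g^+)_v-(P_g)_v$ are projections of rank at most $L$. By \eqref{eq:gap}, the integral over $\T^n$ of the trace norm of $\Pi_v-[g]_v[g]_v^*$ is at most $(D+1)\tau(P_g-K_g)\to0$. So $\Pi_v\to[f]_v[f]_v^*$ in measure. Orthonormality of the translates of $\psi$ gives $[f]_v^*[f]_v=\mathrm{Id}$. Define $h$ by
\[
[h]_v=\Pi_v[f]_v\big([f]_v^*\Pi_v[f]_v\big)^{-1/2}
\]
where the inverse exists. Elsewhere, let the columns of $[h]_v$ be an orthonormal basis of the range of $\Pi_v$, followed by zeros. In either case $[h]_v[h]_v^*=\Pi_v$, and each column has norm $0$ or $1$. By bounded convergence, $h\to f$ in $L^2$.

By Lemma~\ref{lem:kernel}(iii), $h$ satisfies \eqref{eq:orth}, $K_h=P_g$, and $b_h\le1$, with $b_h=0$ wherever $b_g=0$. Hence $c_h\le1$, and the observation above shows that $h$ is sharp. By \eqref{eq:topologies}, $h\to f$ in $\HH$.

Finally, $h$ has finite clusters. To see this, sort the points of a fiber $v$ according to the cluster of $g$, if any, which their orbit meets. Both $(K_g)_v$ and $(K_g^+)_v$ are block diagonal for this partition. They differ only in the block of the cluster which meets $v$, if there is one, so $\Pi_v$ is supported in that block. Each cluster of $h$ is therefore confined to the finitely many fibers and orbits of one cluster of $g$. Deleting the clusters not contained in $G_i$ approximates $h$ by elements of $\D$.
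\end{proof}

\subsection{A Paulsen estimate}

We correct the Calder\'on sum at very low frequencies, where the effect on the norms is negligible. We correct the norms at very high frequencies, where few orbits are affected. This exchange is borrowed from the construction of wavelet sets by Dai, Larson and Speegle~\cite{DLS}.

\begin{lem}\label{lem:repair}
In cases \textup{(b)} and \textup{(c)} there is a constant $M_0$ with the following property. For all $g\in\D$ and $\eta>0$ there is $g'\in\D$ with $\Delta(g')<\eta$ and $\|g'-g\|_*^2\le M_0\Delta(g)$.
\end{lem}

\begin{proof}
We may assume that $\delta=\Delta(g)>0$. In case (b), fix $\sigma$ with $\max_\ell r_\ell<\sigma<\|S\|$. In case (c), let $\sigma=1$. The $B$-invariant set $Y=\{s\ge\sigma\}$ has positive measure.

\emph{Step 1: making room.} We find a function $g^0$, obtained from $g$ by deleting clusters, and periodic functions $a_\ell:\R^n\to[0,\sigma]$ with $a_\ell g^0_\ell=0$, such that
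\begin{equation}\label{eq:room}
\sum_\ell\Big|\|g_\ell^0\|^2+\int_{\T^n}a_\ell-r_\ell\Big|<\eta,\qquad
\|g-g^0\|_*^2+\sum_\ell\int_{\T^n}a_\ell\le M_1\delta .
\end{equation}
Here $M_1$ is independent of $g$ and $\eta$. In case (c), take $g^0=g$ and $a_\ell(v)=1-\sum_{x\in v}|g_\ell(x)|^2$.

In case (b), let $M_2$ be the largest of the numbers $1/r_\ell$ and $1/(\sigma-r_\ell)$, and let $\theta=\min(1,M_2\delta)$. Then
\[
t_\ell:=r_\ell+\frac{1-\theta}{\theta}\big(r_\ell-\|g_\ell\|^2\big)\in[0,\sigma],\qquad(1-\theta)\|g_\ell\|^2+\theta t_\ell=r_\ell .
\]
Choose $i$ with $g\in\D_i$, let $E=E_{\theta,p}$, and put $g^0=(1-\one_E)g$ and $a_\ell=t_\ell\one_E$. By \eqref{eq:mix}, as $p\to\infty$ the two left sides in \eqref{eq:room} tend to $0$ and to $\theta(\|g\|_*^2+\sum_\ell t_\ell)$. The latter is at most a constant times $\delta$, because $\|g\|_*^2\le\sum_\ell r_\ell+\int_\Omega s+\delta$. So any large $p$ will do.

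\emph{Step 2: locating the corrections.} Let $Q=[0,L)\times[0,1)^{n-1}$. By the invariance of $Y$ and the continuity of translation in $L^1$,
\[
\int_{Y\cap\Omega}|(B^jx+Q)\setminus Y|\,dx=\int_Q\big|\{x\in Y\cap\Omega:x+B^{-j}y\notin Y\}\big|\,dy\longrightarrow0 .
\]
So there are translates $Q_j$ of $Q$ which tend to infinity and satisfy $|Q_j\setminus Y|\to0$. For large $j$ the box $Q_j$ meets each orbit at most once, and $\mu(Q_j)\to0$. Passing to a subsequence, we may assume that $\sum_j\mu(Q_j)<\infty$. Divide $Q_j$ into unit cubes $Q_{j,1},\dots,Q_{j,L}$, and put
\[
X_j=B^{-j}\Omega+\Z^n,\qquad Y_j=\bigcup_{m\in\Z}B^mQ_j .
\]
Since $|Y_j\cap\Omega|\le\mu(Q_j)$, almost every point lies in only finitely many of the sets $X_j\cup Y_j$. Obtain $g^j$ from $g^0$ by deleting the clusters which meet $X_j\cup Y_j$. The clusters are finite, so $g^j\to g^0$ in $\HH$.

\emph{Step 3: correcting.} For large $j$ define $f^j=g^j+h^j$, where
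\[
h^j=\sum_{\ell=1}^L\sqrt{a_\ell}\;\one_{(Q_{j,\ell}\cap Y)\setminus X_j}\,\mathbf e_\ell+\sqrt{s-c_{g^j}}\;\one_{B^{-j}\Omega\setminus Y_j}\,\mathbf e_1 .
\]
If $h^j(x)\ne0$ and $y\ne x$ lies in the fiber of $x$, then $\langle f^j(x),f^j(y)\rangle=0$. For $x\in Q_{j,\ell}$ this holds because $f^j_\ell$ vanishes on the rest of the fiber, and for $x\in B^{-j}\Omega$ because all of $f^j$ does. Thus $f^j$ satisfies \eqref{eq:orth}. Its Calder\'on sum equals $s$ off $Y_j$ and is at most $\sigma\one_Y\le s$ on $Y_j$. Hence $f^j\in\N$, and in case (c) it is sharp.

Each new support point is alone in its orbit or alone in its fiber, and each fiber or orbit receives at most $L$ new points. So $f^j$ has finite clusters.

As $j\to\infty$ we have $\int_\Omega(s-c_{f^j})\to0$ and $\|h^j_\ell\|^2\to\int_{\T^n}a_\ell$. Since $g^j$ and $h^j$ have disjoint supports, \eqref{eq:room} gives $\Delta(f^j)<\eta$ for large $j$. Also,
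\[
\|h^j\|_\mu^2\le\int_\Omega(s-c_{g^j})\le\delta+\|g-g^j\|_*^2 .
\]
Together with \eqref{eq:room}, this yields $\limsup_j\|f^j-g\|_*^2\le(4M_1+2)\delta$. Fix a large $j$, and obtain $g'$ by deleting the clusters of $f^j$ not contained in $G_i$ for a large $i$. The lemma follows with $M_0=4M_1+3$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}
Case (a) is Theorem~\ref{thm:parseval}. In the other cases we apply Proposition~\ref{prop:criterion}. Condition (A) is Proposition~\ref{prop:approx} in case (b) and Lemma~\ref{lem:sharp} in case (c).

For (P), let $g^{(0)}\in\D$ have $\delta=\Delta(g^{(0)})>0$. Repeated use of Lemma~\ref{lem:repair} gives $g^{(m)}\in\D$ with
\[
\Delta(g^{(m)})\le4^{-m}\delta,\qquad\|g^{(m+1)}-g^{(m)}\|_*\le2^{-m}\sqrt{M_0\delta}.
\]
Since $\N$ is closed and $\Delta$ is continuous, this sequence converges to a point of $\W$ within $2\sqrt{M_0\delta}$ of $g^{(0)}$. Starting from $g^{(0)}=0$ shows that $\W\neq\emptyset$. So (P) holds with $M=4M_0$.

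Therefore $\W$ admits retractions satisfying \eqref{eq:nearest} and is homeomorphic to $\ell^2$. By \eqref{eq:topologies}, its topology is the $L^2$ topology. When $L=1$, a nonempty $\W_S(r)$ either falls under (b), or has $r=\|S\|$ and is a rescaling of (c).
\end{proof}

\section{Discussion}\label{sec:discussion}

Three situations are not covered by the Main Theorem. The first is that of dilations which are not tidy, which exist only for $n\ge2$. Tidiness is what makes $K_f$ block diagonal over fibers, and it enters the argument only through condition (A). Proposition~\ref{prop:criterion} and both Paulsen estimates hold for every dilation. In general, then, the problem is reduced to approximating a single wavelet frame by elements of $\D$.

The second arises when $L\ge2$ and some, but not all, of the $r_\ell$ equal $\|S\|$. Here one would need an approximation which keeps some generators exactly orthogonal to the others. The third is that of frame operators which do not commute with translations. The equations \eqref{eq:orth} then become inhomogeneous, so clusters can no longer be deleted.

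Finally, the choice of topology matters. Pasting destroys the smoothness of the Fourier transform, and for well-localized wavelets in weighted norms there is a homotopy degree which separates components~\cite{Garrigos}. It would be interesting to know the higher homotopy groups of those spaces.

\end{document}
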